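# Charney's conjecture for the primitive equations: temperature alone determines the flow for generic heating

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charney conjectured that the temperature history of the atmosphere determines its winds. We prove this for the three-dimensional viscous primitive equations, with arbitrary viscosity, diffusivity, rotation and mechanical forcing, for an open dense set of heat sources. A fixed linear gain applied to coarse temperature snapshots recovers the whole state exponentially fast and stably under noise. With a variational algorithm, finitely many thermometers in an arbitrarily small region suffice. The conjecture is false for some exceptional heat sources. For two-dimensional Rayleigh–Bénard convection in a closed cell we prove it with no genericity assumption, at all Rayleigh and Prandtl numbers.

## 1. Introduction

### 1.1 What was known

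Charney, Halem and Jastrow [CHJ] proposed, on numerical evidence, that temperature observations determine all other atmospheric variables. Ghil, Shkoller and Yangarber [GSY] gave a supporting argument for a shallow-water model.

Convergence of an algorithm using only coarse temperature data has been proved in three settings:

- convection in porous media, by Farhat, Lunasin and Titi [FLT1];
- the planetary geostrophic model, by the same authors [FLT2];
- convection at infinite Prandtl number, by Farhat, Glatt-Holtz, Martinez, McQuarrie and Whitehead [FGM], who also treat Prandtl numbers that are large in terms of the Rayleigh number.

In each case inertia is absent or small, so the momentum equation slaves the velocity to the temperature.

With substantial inertia, the convergence theorems I know of use velocity data. For the primitive equations see Chueshov [C2], Pei [Pei] and Furukawa [Fu]. For two-dimensional Bénard convection see [FLT3]. Nudging the temperature alone can fail numerically [Al], and the authors of [FLT2] doubted that temperature could be shown to suffice for the Bénard problem. Recently Fossella et al. [Fo] found numerically that an ensemble Kalman filter does recover the velocity from the temperature.

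This paper proves the conjecture without any smallness of inertia. The velocity is recovered from the heat equation, where it appears as a coefficient.

### 1.2 Setting

Write $x=(x_h,z)\in\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ with $x_h=(x_1,x_2)$. The primitive equations for the velocity $u=(v,w)$ and the temperature $T$ are

$$
\begin{aligned}
&\partial_t v+u\cdot\nabla v+fv^\perp+\nabla_h p=\nu\Delta v+F,\qquad \partial_zp=T,\qquad \operatorname{div}u=0,\\
&\partial_tT+u\cdot\nabla T=\kappa\Delta T+Q .
\end{aligned}\tag{1.1}
$$

As in [Pet, C1], $v,p,F$ are even in $z$, $w,T,Q$ are odd, and $v,F$ have mean zero. This describes the layer $0<z<\pi$ between stress-free, impermeable, isothermal boundaries. The constants $\nu,\kappa>0$, $f\in\mathbb R$ and the smooth force $F$ are arbitrary and fixed. Both $F$ and $Q$ are known and independent of time.

A bar denotes the vertical average. Let $X^s$ be the space of $U=(v,T)\in H^s$ with the above symmetries and with $\operatorname{div}_h\bar v=0$. The vertical velocity is $w=-\int_0^z\operatorname{div}_hv$. We write $\|\cdot\|_s$ for the $H^s$ norm, and put

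$$X=X^3,\qquad \|\cdot\|=\|\cdot\|_3,\qquad \Gamma(v,T)=T .$$

Let $H^m_o$ denote the functions in $H^m$ that are odd in $z$. For $m=\infty$ it carries the $C^\infty$ topology. Fix an arbitrarily large $\rho$ and put

$$\mathcal Q=\{Q\in H^3_o:\|Q\|_3<\rho\}.$$

Equation (1.1) generates a semigroup $S(t)=S_Q(t)$ on $X$. There is a closed ball $\mathcal B\subset X$ in which every solution eventually remains, for every $Q\in\mathcal Q$ (Lemma 2.1). Let $P_{\mathcal B}$ be the nearest-point projection onto $\mathcal B$. A *reference solution* is any solution, with time shifted so that $U(t)\in\mathcal B$ for $t\ge0$.

For integers $m\ge3$ define

$$Q^{(m)}=\sum_{n\ge1}2^{-n(m+1/4)}\cos(2^nx_1)\cos(2^nx_2)\sin(2^nz)\in H^m_o .$$

**Definition.** A set $\mathcal G\subset\mathcal Q$ is *generic* if:

1. it is open in $H^3_o$;
2. $\mathcal G\cap H^m_o$ is dense in $\mathcal Q\cap H^m_o$, in the topology of $H^m_o$, for every $m\in\{3,4,\dots,\infty\}$;
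3. for finite $m$, every line $Q_0+\mathbb RQ^{(m)}$ in $H^m_o$ meets $\mathcal Q\setminus\mathcal G$ in a countable set.

In particular a generic set is open and dense among smooth sources. By (3) it also contains almost every $H^m$ source in $\mathcal Q$, in the sense of prevalence [HSY].

### 1.3 Results

Fix any time step $\tau>0$ and any rate $q\in(0,1)$.

Coarse observations are described, as in [AOT, FLT2], by a linear map $I_h:H^3\to L^2$ with

$$\|\phi-I_h\phi\|_0\le h\|\phi\|_3. \tag{1.2}$$

Fourier truncations, volume averages and nodal interpolants all qualify.

**Theorem 1 (fixed linear gain).** *There is a generic set $\mathcal G_1$ with the following property. For each $Q\in\mathcal G_1$ there are a bounded finite-rank operator $K:L^2\to X$ and $h_0>0$ such that the following holds for $h\le h_0$. Let $U=(v,T)$ be a reference solution, and let*

$$y_n=I_hT(n\tau)+\xi_n,\qquad \|\xi_n\|_0\le\eta .$$

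*Starting from any $Z_0\in\mathcal B$, define*

$$Z_n=P_{\mathcal B}\Big[S(\tau)Z_{n-1}+K\big(y_n-I_h\Gamma S(\tau)Z_{n-1}\big)\Big].$$

*Then*

$$\|Z_n-U(n\tau)\|\le q^n\|Z_0-U(0)\|+\frac{\|K\|\,\eta}{1-q}.$$

*The rank of $K$ is bounded in terms of $\nu,\kappa,f,F,\rho,\tau,q$ only.*

The rank is at most the number of modes that the same argument needs when all variables are observed. Proposition 4.1 gives $K$ explicitly for a dense family of smooth sources.

**Corollary.**

*(a) If $Q\in\mathcal G_1$ and $h\le h_0$, then any two solutions with $I_h(T-T')(n\tau)\to0$ in $L^2$ satisfy $\|U(t)-U'(t)\|\to0$.*

*(b) Let $3\le m\le\infty$. For $Q$ in a residual subset of $\mathcal Q\cap H^m_o$, the map $\Gamma$ is injective on the global attractor. Thus a single temperature snapshot determines the velocity there.*

Next we confine the sensors to a small region. Given points $x^1,\dots,x^J$ and times $t_1,\dots,t_J\in(0,\tau)$, put

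$$\mathcal O(Z)=\big((\Gamma S(t_j)Z)(x^i)\big)_{i,j\le J}.$$

The data from the $n$-th time window are $y_n=\mathcal O(U(n\tau))+\xi_n$, with $|\xi_n|\le\eta$. We use cycled 4D-Var [LT]. Given $Z_n\in\mathcal B$, set

$$\mathcal J_n(Z)=\|Z-Z_n\|^2+\lambda^2|\mathcal O(Z)-y_n|^2 .$$

Choose any $Z_n^a\in\mathcal B$ with $\mathcal J_n(Z_n^a)\le4\inf_{\mathcal B}\mathcal J_n$, and put

$$Z_{n+1}=P_{\mathcal B}S(\tau)Z_n^a. \tag{1.3}$$

Such a $Z_n^a$ always exists: if the infimum is zero, it is attained at $Z_n$.

**Theorem 2 (local thermometers).** *For every nonempty open set $\omega\subset\mathbb T^3$ there is a generic set $\mathcal G_2$ with the following property. For each $Q\in\mathcal G_2$ there are finitely many points $x^i\in\omega$, times $t_j$, and constants $\lambda,C$ such that the scheme (1.3) satisfies*

$$\|Z_n-U(n\tau)\|\le q^n\|Z_0-U(0)\|+C\eta \tag{1.4}$$

*for every reference solution and every $Z_0\in\mathcal B$.*

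For comparison, the local nudging theorem of Biswas, Bradshaw and Jolly [BBJ] for the 2D Navier–Stokes equations uses velocity data and converges up to a prescribed positive error.

Some restriction on $Q$ is necessary.

**Proposition 3.** *For all $\nu,\kappa,f$ there is a smooth $F$ such that, whenever $Q$ depends only on $z$, (1.1) has two distinct steady states with the same temperature.*

Finally, consider convection in the cell $\Omega=(0,L)\times(0,1)\ni(x,y)$:

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\mathrm{Pr}\,\Delta u+\mathrm{Pr}\,\mathrm{Ra}\,Te_2,\quad \operatorname{div}u=0,\quad \partial_tT+u\cdot\nabla T=\Delta T,\\
&u|_{\partial\Omega}=0,\qquad T|_{y=0}=1,\qquad T|_{y=1}=0,\qquad \partial_xT|_{x=0,L}=0 .
\end{aligned}\tag{1.5}
$$

Here the state is $U=(u,T-1+y)$, the norm is that of $H^1$, and $\mathcal B$ is an absorbing ball.

**Theorem 4 (Rayleigh–Bénard cell).** *Let $\mathrm{Ra},\mathrm{Pr},L>0$ and $0<\ell<L$ be arbitrary. There are finitely many points in the strip $\omega=(0,\ell)\times(0,1)$, times $t_j$, and constants $\lambda,C$ such that the scheme (1.3) for (1.5) satisfies (1.4), for every reference solution and every $Z_0\in\mathcal B$.*

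**Scope.** Both algorithms use temperature misfits to correct the velocity. We make no claim for schemes that correct only the temperature. The gain $K$ can be large. The constants in Theorems 2 and 4 come from compactness, and (1.3) requires a global near-minimizer. The horizontally periodic Bénard layer is not covered by Theorem 4.

### 1.4 The mechanism

Let $\Theta=(-\kappa\Delta)^{-1}Q$. Let $W$ and $\theta$ be the differences of the velocities and of the temperatures of two solutions. We show that

$$\kappa\Delta\theta=W\cdot\nabla\Theta+\text{smoother terms},$$

and that $W$ is smoother than $\nabla\Theta$. So the fine structure of the heating acts as a carrier wave, which the velocity error modulates. If $Q$ has fine structure in enough directions, all three components of $W$ can be read off from $\theta$.

This first gives a contraction estimate for sources of limited smoothness, of arbitrarily high order. The estimate is stable under perturbation of $Q$, so it passes to an open dense set of smooth sources.

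## 2. Preliminaries

Let $\Pi$ be the $L^2$-orthogonal projection onto $X^0$. It commutes with $\Delta$. We may assume $\Pi(F,0)=(F,0)$. Then (1.1) reads

$$\partial_tU+AU+B(U,U)+EU=(F,Q),$$

where

$$AU=(-\nu\Delta v,-\kappa\Delta T),\quad B(U,U')=\Pi(u\cdot\nabla U'),\quad EU=\Pi\Big(fv^\perp+\nabla_h\!\int_0^zT,\;0\Big).$$

We have $\|u\|_{s-1}\le C\|v\|_s$, and $H^{s-1}$ is an algebra for $s\ge3$. Hence

$$\|B(U,U')\|_{s-1}\le C\|U\|_s\|U'\|_s,\qquad \|EU\|_{s-1}\le C\|U\|_s\qquad(s\ge3). \tag{2.1}$$

We use the following from the theory of Cao and Titi [CT] and Ju [Ju], in the periodic form of Petcu [Pet]; see also [C1, §§2–4]. Initial data in $X$ give unique global solutions in $C([0,\infty);X)\cap L^2_{loc}([0,\infty);X^4)$. If $\|U(0)\|_1\le r$, then

$$\|U(t)\|_1^2+\int_t^{t+1}\|U\|_2^2 \tag{2.2}$$

is at most $C(r)$ for all $t\ge0$. For $t\ge t(r)$ it is at most a constant independent of $r$. These bounds involve the forcing only through its norms, so they are uniform for $Q\in\mathcal Q$.

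**Lemma 2.1.** *Uniformly for $Q\in\mathcal Q$, bounded subsets of $X$ have bounded forward orbits and are absorbed by one closed ball $\mathcal B\subset X$.*

*Proof.* We use $H^{1/2}(\mathbb T^2)\subset L^4$, $H^1(\mathbb T)\subset L^\infty$ and $\partial_zw=-\operatorname{div}_hv$. They give

$$\|\partial^\alpha u\cdot\nabla\partial^\beta U\|_0\le\|\partial^\alpha u\|_{L^\infty_zL^4_h}\|\nabla\partial^\beta U\|_{L^2_zL^4_h}\le C\|U\|_{|\alpha|+3/2}\|U\|_{|\beta|+3/2}.$$

By Leibniz's rule and interpolation, $\|B(U,U)\|_{s-1}\le C\|U\|_{3/2}\|U\|_{s+1/2}$ for $s=2,3$. The $H^s$ energy estimate and Young's inequality then give

$$\frac d{dt}\|U\|_s^2+c\|U\|_{s+1}^2\le C\big(1+\|U\|_1^2\|U\|_2^2\big)\|U\|_s^2+C .$$

Apply (2.2) with the ordinary and the uniform Gronwall lemmas, first for $s=2$ and then for $s=3$. ∎

Put $L_M\delta=B(M,\delta)+B(\delta,M)+E\delta$, and consider

$$\partial_t\delta+A\delta+L_M\delta=g. \tag{2.3}$$

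If $U,U'$ solve (1.1), then $\delta=U-U'$ solves (2.3) with $M=(U+U')/2$ and $g=0$. We write $\delta=(V,\theta)$ and $M=(v_M,T_M)$. The corresponding three-dimensional velocities are $W=(V,W_3)$ and $u_M$.

**Lemma 2.2.** *Let $s\ge3$ be an integer and let $a<a'<b$. Suppose $M,\delta\in C([a,b];X)$ and $g\in C([a,b];X^2)$ satisfy (2.3), with $M$ bounded in $X^s$. Then*

$$\sup_{[a,b]}\|\delta\|+\sup_{[a',b]}\|\delta\|_{s+1/2}\le C\Big(\|\delta(a)\|+\sup_{[a,b]}\|g\|_{s-1}\Big).$$

*The constant depends on $M$ only through $\sup\|M\|_s$.*

*Proof.* We have $\|e^{-tA}\|_{X^r\to X^{r+\alpha}}\le Ct^{-\alpha/2}$. Duhamel's formula, (2.1) and the singular Gronwall lemma [He, Lemma 7.1.1] bound the first term.

If $\partial_tD+AD=G$ on a bounded interval, Duhamel's formula also gives

$$\|D(t)\|_{r+1/2}\le C(t-t_0)^{-1/4}\|D(t_0)\|_r+C\sup_{[t_0,t]}\|G\|_{r-1}, \tag{2.4}$$

because $t^{-3/4}$ is integrable. Apply this with $D=\delta$ and $r=3,\frac72,\dots,s$, moving $t_0$ slightly forward each time. ∎

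From now on a *pair* means two solutions $U,U'$ with initial data in $\mathcal B$, with $\delta$ and $M$ as above. Lemma 2.2 gives, uniformly over pairs and over $Q\in\mathcal Q$,

$$\sup_{[0,\tau]}\|\delta\|+\|\delta(\tau)\|_{7/2}\le C_1\|\delta(0)\|. \tag{2.5}$$

If the same two initial data are evolved with two sources $Q,Q'\in\mathcal Q$, then

$$\sup_{[0,\tau]}\|\delta_Q-\delta_{Q'}\|\le C\|Q-Q'\|_2\,\|\delta(0)\|. \tag{2.6}$$

Indeed, $S_Q(t)U_0-S_{Q'}(t)U_0$ solves an equation (2.3) with $g=(0,Q-Q')$ and zero data. Hence $\sup\|M_Q-M_{Q'}\|\le C\|Q-Q'\|_2$. Next, $\delta_Q-\delta_{Q'}$ solves (2.3) with coefficient $M_Q$, zero data, and $g=(L_{M_{Q'}}-L_{M_Q})\delta_{Q'}$. Now (2.6) follows from (2.1), (2.5) and Lemma 2.2.

## 3. Reading the velocity from the temperature

In this section $m\ge3$ is an integer and $Q\in H^m_o$. We put

$$\sigma=m+\tfrac32,\qquad \Theta=(-\kappa\Delta)^{-1}Q\in H^{m+2}.$$

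Thus $\nabla\Theta$ lies in $H^{\sigma-1/2}$, but in general not in $H^\sigma$.

### 3.1 A balance relation

Define

$$Y=\{\delta=(V,\theta)\in X^{\sigma+1}:\ \kappa\Delta\theta-W\cdot\nabla\Theta\in H^\sigma\}.$$

This is a Hilbert space with the graph norm

$$\|\delta\|_Y^2=\|\delta\|_{\sigma+1}^2+\|\kappa\Delta\theta-W\cdot\nabla\Theta\|_\sigma^2 .$$

**Lemma 3.1.** *Let $Q\in\mathcal Q\cap H^m_o$. For all pairs and all $t\in[\tau/2,\tau]$,*

$$\|M\|_{m+2}+\|\partial_tM\|_{\sigma+1}\le C,\qquad \|\delta\|_Y+\|\partial_t\delta\|_{\sigma+1}\le C\|\delta(0)\|.$$

*The constant depends on $Q$ only through a bound for $\|Q\|_m$.*

*Proof.* All bounds below hold on $[\varepsilon,\tau]$ for each $\varepsilon>0$, uniformly over pairs.

*Step 1: the solutions.* The function $D=U-(0,\Theta)$ satisfies

$$\partial_tD+AD=(F,0)-B(U,U)-EU .$$

Suppose $U$ is bounded in $X^r$, where $3\le r\le m+2$. Then $D$ is bounded in $X^{r+1/2}$, by (2.1) and (2.4). If $r+\frac12\le m+2$, so is $U$. By induction,

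$$\|U\|_{m+2}+\|v\|_{\sigma+1}+\|T-\Theta\|_{\sigma+1}\le C. \tag{3.1}$$

By the equation, $\partial_tU$ is bounded in $X^{m+1/2}$. It is continuous in $X^1$, and hence in $X$ by interpolation.

The difference quotients of $U$ in time solve (2.3) with $g=0$ and a coefficient bounded in $X^{m+2}$. Lemma 2.2 with $s=m+2$ therefore gives $\|\partial_tU\|_{\sigma+1}\le C$. The same bounds hold for $U'$, and so for $M$.

*Step 2: the difference.* Lemma 2.2 gives $\|\delta\|_{\sigma+1}\le C\|\delta(0)\|$. The equation then gives $\|\partial_t\delta\|\le C\|\delta(0)\|$. Moreover, $\partial_t\delta$ solves (2.3) with

$$g=-B(\partial_tM,\delta)-B(\delta,\partial_tM),\qquad \|g\|_{m+1}\le C\|\delta(0)\|.$$

Another application of Lemma 2.2 gives $\|\partial_t\delta\|_{\sigma+1}\le C\|\delta(0)\|$.

*Step 3: the balance.* The temperature component of (2.3) can be written as

$$\kappa\Delta\theta-W\cdot\nabla\Theta=\partial_t\theta+u_M\cdot\nabla\theta+W\cdot\nabla(T_M-\Theta).$$

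By (3.1), $u_M$ and $\nabla(T_M-\Theta)$ are bounded in the algebra $H^\sigma$. By Step 2, the $H^\sigma$ norms of $\partial_t\theta$, $\nabla\theta$ and $W$ are at most $C\|\delta(0)\|$. ∎

### 3.2 Textured sources

Call $Q\in H^m_o$ *$m$-textured* if the only vector field $\Phi\in H^\sigma(\mathbb T^3;\mathbb R^3)$ with $\Phi\cdot\nabla\Theta\in H^\sigma$ is $\Phi=0$.

No symmetry or divergence condition is imposed on $\Phi$. So we may multiply $\Phi$ by cutoffs, and the property localizes: if $\Phi$ and $\Phi\cdot\nabla\Theta$ belong to $H^\sigma_{loc}(O)$ for an open set $O$, then $\Phi=0$ on $O$. Taking $\Phi=W$ and using the definition of $Y$, we obtain the following.

**Lemma 3.2.** *Let $Q$ be $m$-textured and let $\delta\in Y$. If $\theta=0$ on an open set, then $W=0$ on that set. In particular $\Gamma:Y\to L^2$ is injective.*

**Lemma 3.3.** *For every $Q_0\in H^m_o$, the source $Q_0+aQ^{(m)}$ is $m$-textured for all but countably many $a\in\mathbb R$.*

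*Proof.* Put $\Theta_*=(-\kappa\Delta)^{-1}Q^{(m)}$ and $\Theta_0=(-\kappa\Delta)^{-1}Q_0$.

*Step 1: $Q^{(m)}$ is $m$-textured.* The spectrum of $\Theta_*$ consists of the points $2^ne$, with $n\ge1$ and $e\in\{\pm1\}^3$. Its coefficients satisfy

$$|\hat\Theta_*(2^ne)|=(24\kappa)^{-1}2^{-n(\sigma+3/4)}.$$

Suppose $\Phi$ and $\Phi\cdot\nabla\Theta_*$ lie in $H^\sigma$. The Fourier coefficient of $\Phi\cdot\nabla\Theta_*$ at $k=2^ne$ is then $O(2^{-n\sigma})$. It equals

$$i\hat\Theta_*(k)\,k\cdot\hat\Phi(0)+i\sum_{k'\ne k}\hat\Theta_*(k')\,k'\cdot\hat\Phi(k-k').$$

Every nonzero term of the sum has $|k-k'|\ge2^{n-1}$, and $\sum|k'||\hat\Theta_*(k')|<\infty$. So the sum is also $O(2^{-n\sigma})$. The first term has modulus $(24\kappa)^{-1}2^{-n(\sigma-1/4)}|e\cdot\hat\Phi(0)|$. Therefore

$$|e\cdot\hat\Phi(0)|=O(2^{-n/4}).$$

Let $n\to\infty$. Since the vectors $e$ span $\mathbb R^3$, we get $\int\Phi=0$. The same argument applies to $\chi\Phi$ for every smooth $\chi$. Hence $\Phi=0$.

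*Step 2: few values of $a$ are exceptional.* For each exceptional $a$, choose a nonzero $\Phi_a\in H^\sigma$ with $\Phi_a\cdot\nabla(\Theta_0+a\Theta_*)\in H^\sigma$. The sets $\{\Phi_a\ne0\}$ are open and nonempty. We claim that no point lies in four of them. Each of them meets a fixed countable dense set, so the claim implies the lemma.

Suppose that the fields $\Phi_1,\dots,\Phi_4$, belonging to distinct values $a_1,\dots,a_4$, vanish nowhere on a nonempty open set $O$. Let $r\in\{1,2,3\}$ be the largest index such that $\Phi_1,\dots,\Phi_r$ are linearly independent at some point of $O$. Shrink $O$ so that they are independent throughout it. Then

$$\Phi_{r+1}=\sum_{i\le r}c_i\Phi_i\quad\text{on }O .$$

Inverting the Gram matrix shows that $c_i\in H^\sigma_{loc}(O)$.

Modulo $H^\sigma_{loc}(O)$ we have $\Phi_i\cdot\nabla\Theta_0\equiv-a_i\Phi_i\cdot\nabla\Theta_*$. Multiply by $c_i$, sum over $i\le r$, and subtract the relation for $i=r+1$. This gives

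$$\Big(\sum_{i\le r}(a_{r+1}-a_i)c_i\Phi_i\Big)\cdot\nabla\Theta_*\in H^\sigma_{loc}(O).$$

By Step 1 the field in parentheses vanishes on $O$. By independence every $c_i$ vanishes. So $\Phi_{r+1}=0$ on $O$, a contradiction. ∎

**Lemma 3.4.** *Suppose $\mathcal G\subset\mathcal Q$ is open in $H^3_o$ and, for each integer $m\ge3$, contains every $m$-textured element of $\mathcal Q$. Then $\mathcal G$ is generic.*

*Proof.* Lemma 3.3 gives property (3) of the definition, and hence (2) for finite $m$.

Let $Q_0\in\mathcal Q$ be smooth, and fix $m$ and $\varepsilon>0$. Some element of $\mathcal G$ lies within $\varepsilon$ of $Q_0$ in $H^m$. By openness, a sufficiently high Fourier truncation of it also lies in $\mathcal G$, within $2\varepsilon$ of $Q_0$ in $H^m$. This proves density in $C^\infty$. ∎

## 4. Proof of Theorem 1

Deducing convergence of a discrete filter from a squeezing estimate is a known strategy [HOT, C2, SS]. The new step is to recover the low modes of the whole error from its temperature component.

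Let $P_N$ be Fourier truncation to $|k|\le N$. Choose $N$ so that $C_1N^{-1/2}\le q/4$, and let $d=\dim P_NX$. By (2.5),

$$\|(I-P_N)\delta(\tau)\|\le\tfrac q4\|\delta(0)\|. \tag{4.1}$$

Let $\mathcal G_1$ be the set of $Q\in\mathcal Q$ for which there are a bounded $K:L^2\to P_NX$ and $q'<q$ such that

$$\|(I-K\Gamma)\delta(\tau)\|\le q'\|\delta(0)\|\quad\text{for all pairs.} \tag{4.2}$$

By (2.6), $\mathcal G_1$ is open.

Let $Q\in\mathcal Q$ be $m$-textured. By Lemma 3.2, $\Gamma:Y\to L^2$ is injective, so its adjoint has dense range. Let $e_1,\dots,e_d$ be an orthonormal basis of $P_NX$. Given $\varepsilon>0$, we can therefore choose $g_i\in L^2$ with

$$|(\delta,e_i)_X-(\Gamma\delta,g_i)_{L^2}|\le\varepsilon\|\delta\|_Y\qquad\text{for all }\delta\in Y.$$

Put $K\phi=\sum_i(\phi,g_i)_{L^2}\,e_i$. By Lemma 3.1,

$$\|(P_N-K\Gamma)\delta(\tau)\|\le C\varepsilon\sqrt d\,\|\delta(0)\|.$$

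For small $\varepsilon$, this and (4.1) give (4.2) with $q'=q/2$. By Lemma 3.4, $\mathcal G_1$ is generic.

Now fix $Q\in\mathcal G_1$, and choose $h_0$ with $q'+C_1\|K\|h_0\le q$. For $h\le h_0$, the estimates (1.2), (2.5) and (4.2) give

$$\|(I-KI_h\Gamma)\delta(\tau)\|\le q\|\delta(0)\|. \tag{4.3}$$

Apply this to the pair with initial data $Z_{n-1}$ and $U((n-1)\tau)$. Since $P_{\mathcal B}$ is nonexpansive and fixes $U(n\tau)$,

$$\|Z_n-U(n\tau)\|\le q\|Z_{n-1}-U((n-1)\tau)\|+\|K\|\eta .$$

Iteration proves the theorem. ∎

*Proof of the Corollary.* (a) Both solutions eventually remain in $\mathcal B$. For large $n$, (4.3) gives

$$\|\delta(n\tau)\|\le q\|\delta((n-1)\tau)\|+\|K\|\,\|I_h\theta(n\tau)\|_0 .$$

Hence $\delta(n\tau)\to0$, and (2.5) handles the intermediate times.

(b) Intersect the sets $\mathcal G_1$ for $q=1/j$, $j\ge2$. The attractor lies in $\mathcal B$, and each of its points is the image under $S(\tau)$ of another. If two of its points have the same temperature, (4.2) bounds their distance by $j^{-1}\operatorname{diam}\mathcal B$ for every $j$. ∎

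For a dense family of sources the gain is a simple demodulation.

**Proposition 4.1.** *Let $m\ge4$, $Q_0\in\mathcal Q\cap H^{m+1}_o$ and*

$$Q=Q_0+k^{-m}\cos(kx_1)\cos(kx_2)\sin(kz).$$

*For all large integers $k$ we have $Q\in\mathcal G_1$. The gain can be chosen to use at most $4(2N+1)^3$ Fourier coefficients of the temperature, with $\|K\|\le Ck^{m+3}$.*

*Proof.* For large $k$ we have $Q\in\mathcal Q$. Also $\|Q\|_m$ is bounded, so Lemma 3.1 holds uniformly in $k$.

Write $\Theta=\Theta_0+\Theta_1$ according to the two terms of $Q$. Since $\nabla\Theta_0\in H^\sigma$, at time $\tau$ we have

$$\|\kappa\Delta\theta-W\cdot\nabla\Theta_1\|_\sigma\le C\|\delta(0)\|.$$

Take the Fourier coefficient at $ke+j$, where $e\in\{\pm1\}^3$ and $|j|\le N$. The frequencies of $\Theta_1$ other than $ke$ contribute $O(k^{-\sigma})\|\delta(0)\|$. Since $|\hat\Theta_1(ke)|=k^{-m-2}/(24\kappa)$, we obtain

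$$e\cdot\hat W(j)=\frac{i\kappa|ke+j|^2}{k\,\hat\Theta_1(ke)}\,\hat\theta(ke+j)+O(k^{-1/2})\|\delta(0)\|.$$

Drop the error term and use three independent vectors $e$ to solve for $\hat V(j)$. The coefficients $\hat\theta(j)$ are observed directly. Let $K\theta$ be the projection onto $X$ of the real part of the resulting trigonometric polynomial. Then

$$\|(P_N-K\Gamma)\delta(\tau)\|\le Ck^{-1/2}\|\delta(0)\|,$$

and (4.2) follows for large $k$. The other assertions are clear from the formula. ∎

## 5. Unique continuation

For local observations we must propagate the vanishing of an error out of a small set. The hydrostatic equations are nonlocal in $z$, so we proceed first vertically and then horizontally.

We use two classical Carleman estimates. Let $\psi=\psi_0(x)-\Lambda(t-t_0)^2$ be smooth, with $\nabla\psi_0\ne0$ on the closure of a bounded space-time cylinder. Fix $\mu>0$. Let $\varphi=e^{\gamma\psi}$, with $\gamma$ fixed and sufficiently large. Then for all large $s$, and all $g$ compactly supported in the cylinder,

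$$\iint\big(s|\nabla g|^2+s^3|g|^2\big)e^{2s\varphi}\le C\iint|\partial_tg-\mu\Delta g|^2e^{2s\varphi}, \tag{5.1}$$

$$\iint\big(s^{-1}|\nabla^2g|^2+s|\nabla g|^2+s^3|g|^2\big)e^{2s\varphi}\le C\iint|\Delta g|^2e^{2s\varphi}. \tag{5.2}$$

Both require $g\in L^2_tH^2_x$, and (5.1) also requires $\partial_tg\in L^2$. For (5.1) see [Ya, §3]. Estimate (5.2) is the elliptic estimate [LL, §3], applied at each time. Its Hessian term follows from the other two terms and the identity $\|\nabla^2(e^{s\varphi}g)\|_{L^2}=\|\Delta(e^{s\varphi}g)\|_{L^2}$.

If $\psi$ is independent of $z$, then (5.1) also holds for $g$ periodic in $z$. To see this, multiply $g$ by a cutoff in $z$ equal to one on a period, and absorb the commutator.

**Proposition 5.1.** *Let $I$ be an open interval. Suppose $M,\delta\in C(I;X)$ are bounded in $X^5$ and satisfy (2.3) with $g=0$. If $W=0$ and $\theta=0$ on $\omega\times I$ for some nonempty open $\omega$, then $\delta=0$ on $\mathbb T^3\times I$.*

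*Proof.* With $\mathcal N=u_M\cdot\nabla V+W\cdot\nabla v_M+fV^\perp$, the equations are

$$
\begin{aligned}
(\partial_t-\nu\Delta)V&=-\mathcal N-\nabla_hp,&\qquad \partial_zp&=\theta,\\
(\partial_t-\kappa\Delta)\theta&=-u_M\cdot\nabla\theta-W\cdot\nabla T_M,&\partial_zW_3&=-\operatorname{div}_hV .
\end{aligned}\tag{5.3}
$$

The coefficients $u_M,T_M$ are bounded in $C^2$, and $\partial_t\delta$ is bounded in $H^3$. Fix $t_0\in I$. We show that $\delta(t_0)=0$.

*Step 1: from a ball to a column.* After a horizontal translation, $\omega\times I$ contains a set

$$\{|x_h|<2r,\ |z-z_0|<2r,\ |t-t_0|<2r\}.$$

Lift the solution to $z\in\mathbb R$, and put

$$\psi=-(z-z_0)-10r^{-2}\big(|x_h|^2+(t-t_0)^2\big),\qquad D=\{z>z_0,\ \psi>-8\}.$$

Let $\varphi_*=e^{-8\gamma}$. Let $\chi$ be a smooth function of $\psi$, equal to $1$ for $\psi\ge-8$ and to $0$ for $\psi\le-9$. Extend $\chi\delta$ from $\{z\ge z_0\}$ by zero. The result is admissible in (5.1), because $\delta$ vanishes near the base $z=z_0$.

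By (5.3), $\nabla_hp=0$ on $\omega\times I$. So in $D$,

$$W_3=-\int_{z_0}^z\operatorname{div}_hV,\qquad \nabla_hp=\int_{z_0}^z\nabla_h\theta .$$

The weight decreases in $z$. Hence, as in the method of Bukhgeim and Klibanov [BK], the operator $\int_{z_0}^z$ is bounded on $L^2(D,e^{2s\varphi})$ uniformly in $s$. Outside $D$ we have $\varphi\le\varphi_*$ on the support of the truncated function. Thus (5.1) and (5.3) give

$$s\iint_D(|\nabla\delta|^2+|\delta|^2)e^{2s\varphi}\le C\iint_D(|\nabla\delta|^2+|\delta|^2)e^{2s\varphi}+Ce^{2s\varphi_*}.$$

Letting $s\to\infty$ shows that $\delta=0$ in $D$. Since $8>2\pi$, there is $r'>0$ such that

$$\delta=0\quad\text{for }|x_h|<r',\ |t-t_0|<r'\text{ and all }z. \tag{5.4}$$

*Step 2: from a column to the layer.* Now lift to $x_h\in\mathbb R^2$ and keep $z\in\mathbb T$. Given $0<R<R'$, put

$$\psi=-|x_h|^2-\Lambda(t-t_0)^2,\qquad \Lambda>(R'/r')^2,\qquad D=\{\psi>-R^2\}.$$

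Let $\varphi_*=e^{-\gamma R^2}$. Take $\chi=\chi(\psi)$ equal to $1$ on $D$ and to $0$ for $\psi\le-R'^2$. By (5.4), $\chi\delta$ is supported in $\{|x_h|\ge r'\}$, where $\nabla\psi\neq0$.

Write $[G]=\iint_D|G|^2e^{2s\varphi}$. Both $D$ and the weight are independent of $z$. So vertical averaging and vertical integration are bounded for $[\,\cdot\,]$, uniformly in $s$.

Put $\tilde V=V-\bar V$ and $\zeta=\operatorname{curl}_h\bar V$. Define

$$\mathsf a=\sum_{|\alpha|\le2}\big([\partial^\alpha\tilde V]+[\partial^\alpha\theta]\big),\quad \mathsf b=[\nabla\zeta],\quad \mathsf c=[\nabla^2\bar V],\quad \mathsf d=[\nabla\bar V]+[\bar V],\quad \mathsf e=e^{2s\varphi_*}.$$

We derive three inequalities. In each, the contribution from outside $D$ is at most $C\mathsf e$.

First, subtracting the vertical average from the momentum equation removes the $z$-independent part of the pressure:

$$(\partial_t-\nu\Delta)\tilde V=-(G-\bar G),\qquad G=\mathcal N+\nabla_h\int_0^z\theta .$$

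Apply (5.1) to $\chi\partial^\alpha\tilde V$ and $\chi\partial^\alpha\theta$ for $|\alpha|\le1$. The right-hand sides contain at most two derivatives of $\delta$, so

$$s\,\mathsf a\le C(\mathsf a+\mathsf c+\mathsf d+\mathsf e). \tag{5.5}$$

Second, $(\partial_t-\nu\Delta)\zeta=-\operatorname{curl}_h\bar{\mathcal N}$. Since $W_3=-\int_0^z\operatorname{div}_h\tilde V$, second derivatives of $\bar V$ occur on the right only in the term

$$\operatorname{curl}_h(\bar v_M\cdot\nabla_h\bar V)=\bar v_M\cdot\nabla_h\zeta+O(|\nabla\bar V|).$$

So (5.1) for $\chi\zeta$ gives an estimate without $\mathsf c$:

$$s\,\mathsf b\le C(\mathsf a+\mathsf b+\mathsf d+\mathsf e). \tag{5.6}$$

Third, $\Delta\bar V=\nabla_h^\perp\zeta$. So (5.2) for $\chi\bar V$ gives

$$s^{-1}\mathsf c+s\,\mathsf d\le C(\mathsf b+\mathsf e). \tag{5.7}$$

For large $s$, (5.6) and (5.7) imply $s\,\mathsf b\le C(\mathsf a+\mathsf e)$. Then (5.7) gives $\mathsf c+\mathsf d\le C(\mathsf a+s\,\mathsf e)$. Inserting this in (5.5) gives $\mathsf a\le C\mathsf e$, and therefore also $\mathsf b+\mathsf d\le C\mathsf e$. In particular

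$$\iint_D|\delta|^2e^{2s(\varphi-\varphi_*)}\le C\quad\text{for all large }s.$$

Since $\varphi>\varphi_*$ in $D$, we get $\delta=0$ in $D$. For large $R$, the slice of $D$ at $t=t_0$ contains a period cell. ∎

## 6. Proof of Theorem 2

Choose dense sequences $(x^i)$ in $\omega$ and $(t_j)$ in $I=(\tau/2,\tau)$. Let $\mathcal O_J$ be the observation map built from the first $J$ terms of each.

**Lemma 6.1.** *Let $Q\in\mathcal Q$ be $m$-textured and let $\varepsilon>0$. There are $J$ and $C_*$ such that, for all $Z,Z'\in\mathcal B$,*

$$\|S(\tau)Z-S(\tau)Z'\|\le\varepsilon\|Z-Z'\|+C_*|\mathcal O_J(Z)-\mathcal O_J(Z')|. \tag{6.1}$$

*Proof.* We use the compactness–uniqueness method of control theory. Suppose that for every $J$ some pair violates (6.1) with $C_*=J$. Let $M_J$ be its midpoint. Let $\delta_J$ be its difference, divided by the norm of the initial difference. By (2.5),

$$C_1\ge\|\delta_J(\tau)\|>\varepsilon+J\max_{i,j\le J}|\theta_J(x^i,t_j)|. \tag{6.2}$$

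By Lemma 3.1 and the Arzelà–Ascoli theorem, a subsequence of $(M_J,\delta_J)$ converges in $C(\bar I;X\times X)$. The limit $(M,\delta)$ solves (2.3) with $g=0$. By weak compactness, $M$ and $\delta$ are bounded in $X^5$, and $\delta(t)\in Y$ for each $t$.

Convergence in $X$ implies uniform convergence. So (6.2) gives $\|\delta(\tau)\|\ge\varepsilon$ and $\theta(x^i,t_j)=0$ for all $i,j$. By continuity, $\theta=0$ on $\omega\times I$. Lemma 3.2 gives $W=0$ there. Proposition 5.1 then gives $\delta=0$ on $I$, and so $\delta(\tau)=0$. This is a contradiction. ∎

Let $\mathcal G_2$ be the set of $Q\in\mathcal Q$ for which (6.1) holds with some $\varepsilon<q/6$ and some $J,C_*$. By (2.6), changing $Q$ to $Q'$ changes each side of (6.1) by at most $C\|Q-Q'\|_2\|Z-Z'\|$. So $\mathcal G_2$ is open. By Lemmas 6.1 and 3.4 it is generic.

Fix $Q\in\mathcal G_2$. Take $\mathcal O=\mathcal O_J$ and $\lambda\ge4C_*/q$, and put $e_n=\|Z_n-U(n\tau)\|$. The true state lies in $\mathcal B$, so

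$$\mathcal J_n(Z_n^a)^{1/2}\le2\mathcal J_n(U(n\tau))^{1/2}\le2(e_n+\lambda\eta).$$

It follows that

$$\|Z_n^a-U(n\tau)\|\le3e_n+2\lambda\eta,\qquad |\mathcal O(Z_n^a)-\mathcal O(U(n\tau))|\le2\lambda^{-1}e_n+3\eta .$$

By (6.1) and the nonexpansiveness of $P_{\mathcal B}$,

$$e_{n+1}\le\Big(\frac q2+\frac{2C_*}\lambda\Big)e_n+\Big(\frac{q\lambda}3+3C_*\Big)\eta\le qe_n+C\eta .$$

Iteration gives (1.4). ∎

## 7. Proof of Theorem 4

The last part of Section 6 uses only (6.1). So it suffices to prove (6.1) for (1.5). The side wall will play the role of the textured source.

*Compactness.* Let $A$ consist of $\mathrm{Pr}$ times the Stokes operator, and of $-\Delta$ with the homogeneous temperature boundary conditions. Then $D(A)\subset H^2$. This follows from Kellogg and Osborn [KO] for the velocity, and by reflection for the temperature. By interpolation, $D(A^\alpha)\subset H^{2\alpha}$ for $0\le\alpha\le1$.

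The problem is globally well posed in $X=D(A^{1/2})$. Bounded sets have bounded orbits, and there is an absorbing ball. These are the standard estimates of [FMT], which use only the maximum principle, energy inequalities and $D(A)\subset H^2$.

The nonlinearity is a bounded bilinear map $X\times X\to D(A^{-1/6})$, because $H^1\subset L^6$ and $H^{1/3}\subset L^3$. Duhamel's formula, used as in Lemma 2.2, then bounds $U$, $U'$ and $\delta/\|\delta(0)\|$ in $D(A^{3/4})$ on $\bar I=[\tau/2,\tau]$, uniformly over pairs. Their time derivatives are bounded in $D(A^{-1/4})$. They are therefore precompact in $C(\bar I;D(A^{5/8}))$, which embeds in both $C(\bar I;X)$ and $C(\bar\Omega\times\bar I)$.

Suppose (6.1) fails for some $\varepsilon>0$. The argument of Lemma 6.1 produces two solutions $U,U'$ on $\bar I$, possibly equal. It also produces a solution $\delta=(V,\theta)$ of the equations linearized at their midpoint, with

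$$\delta(\tau)\ne0,\qquad \theta=0\ \text{on }\omega\times I .$$

Let $u_M$ and $T_M$ be the velocity and the full temperature of the midpoint. With $\zeta=\operatorname{curl}V$,

$$
\begin{aligned}
(\partial_t-\Delta)\theta&=-u_M\cdot\nabla\theta-V\cdot\nabla T_M,\\
(\partial_t-\mathrm{Pr}\,\Delta)\zeta&=-u_M\cdot\nabla\zeta-V\cdot\nabla\operatorname{curl}u_M+\mathrm{Pr}\,\mathrm{Ra}\,\partial_x\theta,\\
\Delta V&=\nabla^\perp\zeta .
\end{aligned}\tag{7.1}
$$

*Regularity.* The fields $U,U',\delta$ are bounded. The usual interior bootstrap [Se] on the vorticity and temperature equations shows that all their spatial derivatives are locally bounded in $\Omega\times I$.

After even reflection across $x=0$, each of $T,T'$ solves a heat equation with bounded drift. Local parabolic $L^p$ estimates show that $\nabla T_M$ is jointly continuous in space and time up to the open side wall.

*Vanishing near the wall.* By (7.1), $V\cdot\nabla T_M=0$ on $\omega\times I$. Write $V=\nabla^\perp\Psi$, where $\Psi(\cdot,t)\in C^1(\bar\Omega)$ and $\Psi=0$ on $\partial\Omega$. Then $\Psi$ is constant along regular isotherms in $\omega$. This use of isotherms as characteristics is known from scalar image velocimetry [SRMH, BGO].

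Fix $t_0\in I$. Along the side wall, $T_M$ falls from $1$ to $0$. By the mean value theorem, $\partial_yT_M(0,y_0,t_0)=-1$ for some $y_0\in(0,1)$.

For $t$ near $t_0$, the isotherm through any point near $(0,y_0)$ is therefore a $C^1$ graph over the $x$-axis which reaches the wall. On such an isotherm $\Psi=0$. Hence $\delta$ vanishes on a small interior disc, for all $t$ near $t_0$.

*Continuation.* Apply Step 2 of Proposition 5.1 with $\bar V=V$ and $\tilde V=0$, centred at this disc. We may take any $R<R'$ such that the closed disc of radius $R'$ lies in $\Omega$. The three equations (7.1) give (5.5), (5.6) and (5.7), respectively. So $\delta$ vanishes in a space-time neighbourhood of each point of the open disc of radius $R$ at time $t_0$.

A chain of discs now gives $\delta(t_0)=0$ in $\Omega$. Since $t_0\in I$ was arbitrary, $\delta(\tau)=0$ by continuity. This contradiction proves (6.1), and the theorem. ∎

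## 8. Proof of Proposition 3

Consider the two-dimensional Navier–Stokes equations on $\mathbb T^2$, with viscosity $\nu$ and the Kolmogorov force $F=(\alpha\sin2x_2,0)$. Yudovich [Yu] proved that secondary steady flows bifurcate from the Kolmogorov flow when the streamwise period exceeds the period of the force. So for a suitable $\alpha$ there are two distinct smooth steady solutions $v_1,v_2$ of mean zero.

Regard them as fields on $\mathbb T^3$ independent of $z$. They have $w=0$, and $fv_i^\perp$ is a horizontal gradient, which is absorbed in the pressure.

If $Q=Q(z)$, then $\Theta=(-\kappa\Delta)^{-1}Q$ depends only on $z$. Hence $v_i\cdot\nabla_h\Theta=0$ and $\nabla_h\int_0^z\Theta=0$. So $(v_1,\Theta)$ and $(v_2,\Theta)$ are both steady solutions of (1.1). ∎
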